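\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\tO}{\widetilde O}
\newcommand{\LL}{\mathbf L}
\newcommand{\PP}{\mathbf P}
\newcommand{\DD}{\mathbf D}
\newcommand{\SC}{\mathbf{SC}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\tR}{\widetilde R}
\newcommand{\tk}{\widetilde\kappa}

\title{Fully Dynamic Uniform Spanning Trees\\ on Expanders and General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give data structures that maintain a uniformly random spanning tree of an unweighted graph under edge insertions and deletions. If the graph has at most $m$ edges and its spectral gap stays above $\gamma$, the expected update time is $O(\gamma^{-2}\log^3 m)$.

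For arbitrary graphs, we obtain expected amortized update time $\tO(m^{33/34})$. In both cases the tree is stored explicitly, and after each update of an oblivious sequence its law is within inverse-polynomial total variation distance of uniform. To our knowledge, these are the first data structures that are faster than drawing a new tree after every update.
\end{abstract}

\section{Introduction}

Uniform spanning trees are a basic object in randomized graph algorithms. They can be generated by random walks~\cite{Wil96}, and their edge probabilities are effective resistances. A long sequence of faster samplers~\cite{KM09,DKPRS17,Sch18} has led to one that runs in nearly linear time~\cite{ALOVV21}.

Much less is understood when the graph changes. The dynamic sampling problem~\cite{FVY19} asks to convert a sample for the old instance into a sample for the new one. Known dynamic samplers~\cite{FVY19,FGY22,LWYZZ26} need the constraints to be local, whereas being a tree is a global constraint. Effective resistances can be maintained in sublinear time~\cite{DGGP19,CGHPS20}, but this only approximates the marginals of single edges. Feder and Mihail~\cite{FM92} showed that one edge exchange per update suffices in principle. Their coupling, however, comes from a matching argument on the set of all trees. Even for bounded-degree expanders, we know of no earlier algorithm that improves on drawing a new tree. That costs $\tO(m)$ time, or $\tO(n)$ time when suitable overestimates of the edge probabilities are available~\cite{ALV22}.

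In this paper we show that a uniform spanning tree can be maintained in sublinear time on every graph, and in polylogarithmic time on expanders. Our starting point is the work of Peng, Sachdeva, Yang and Zhao~\cite{PSYZ26} on dynamic effective resistances in expanders. Following Li and Sachdeva~\cite{LS23}, they read electrical quantities off short random walks. After an update they repair only the affected walks, so that the walks again have exactly the law of fresh ones, and they bound the number of repairs by stationarity. We use short walks to repair a tree in the same sense: each step of a walk proposes an edge exchange. On expanders this gives update time $O(\gamma^{-2}\log^3m)$ (Theorem~\ref{thm:exp}).

On general graphs, short walks do not determine the electrical flow, and stored walks only approximate it. Used directly, such an approximation would bias the tree at every update. We cancel this bias by a correction that needs a Laplacian solve on the whole graph, but only with polynomially small probability. This gives update time $\tO(m^{33/34})$ (Theorem~\ref{thm:gen}).

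On sparse graphs, this is polynomially less than the time needed to write down a tree. For $m\ge n^{34/33}$ it is still sublinear in $m$, but it does not improve on $\tO(n)$. We leave open both $n^{1-\Omega(1)}$ update time for dense graphs without expansion and subpolynomial update time in general.

\subsection{Overview}

To insert $e=\{u,v\}$ we raise its weight continuously from nearly $0$ to $1$, and to delete it we do the reverse. Probability must then move between trees that avoid $e$ and trees that contain it. Two such trees are adjacent if they differ by exchanging $e$ with an edge $f$. We send probability between them in proportion to the electrical $u$--$v$ current on $f$.

Kirchhoff's two laws show that this is correct. The neighbors of a tree without $e$ correspond to a $u$--$v$ path, along which the potential drops always have the same sum. The neighbors of a tree with $e$ correspond to a $u$--$v$ cut, across which the net current is always $1$. Some terms are negative, and we realize them as jumps in the opposite direction, a device that goes back to Bell~\cite{Bel87}. Only differences of jump rates matter, so an unbiased estimate of the current is enough. On an expander, one step of a short walk is such an estimate.

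For general graphs we choose a sparse set of terminals and store random walks between them. As in Durfee, Gao, Goranci and Peng~\cite{DGGP19}, these walks approximate the Schur complement, which gives approximate potentials on the terminals. Fresh short walks then propose exchanges according to the harmonic extension of those potentials.

The error in the potentials makes probability accumulate at some trees. We drain it into a second, rarely used mode of the process, whose potential has the opposite error. The switching rule is the one used in zig-zag samplers~\cite{BFR19}. Evaluating it takes nearly linear time, so we do so only when an alarm rings. The main estimate is that a second set of stored walks gives an alarm rate that bounds the error at almost every tree and is small on average. Computing to high accuracy only when a random choice demands it also appears in the static sampler of~\cite{DKPRS17}.

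\section{Preliminaries}

The input is an unweighted loopless multigraph with $n$ vertices and at most $m$ edges, which stays connected. The updates are fixed in advance, and there are at most $m^c$ of them, for an arbitrary constant $c$. Real arithmetic and drawing a uniform or exponential variable take unit time.

We write $C$ for a sufficiently large constant. A quantity is \emph{negligible} if it can be made smaller than any fixed inverse power of $m$ by increasing $C$. \emph{With high probability} means with negligible failure probability. The notation $\tO$ hides powers of $\log m$, and $z^{\pm}=\max\{\pm z,0\}$.

\begin{definition}[Dynamic uniform spanning tree]
A data structure \emph{maintains a uniform spanning tree} if it stores a spanning tree explicitly and, after each update, the law of that tree is within total variation distance $m^{-c}$ of uniform.
\end{definition}

Let $\LL$ be the Laplacian, $d_a$ the degree of $a$, and $R(a,b)$ the effective resistance. We write $\|y\|_{\LL}^2=y^\top\LL y$ and $y(U)=\sum_{a\in U}y_a$. A pair $(a,b)$ denotes a particular edge, oriented from $a$ to $b$. Let $\cT$ be the set of spanning trees. A \emph{2-forest} is a spanning forest with two components.

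\begin{fact}[Kirchhoff; see~\cite{LP16}]\label{fact:kir}
The number of 2-forests that separate $a$ from $b$ is $|\cT|\,R(a,b)$.
\end{fact}

We use the following algorithms as black boxes.
\begin{itemize}
\item A spanning tree at negligible distance from uniform can be drawn in $\tO(m)$ time~\cite{ALOVV21}. This supplies our initial tree.
\item Symmetric diagonally dominant systems can be solved to negligible error in nearly linear time~\cite{ST04}.
\item Euler-tour trees support links, cuts, connectivity queries and sums of vertex weights over a component in $O(\log m)$ time~\cite{HK99}.
\item Some spanning forest of a dynamic graph can be maintained deterministically in $\tO(1)$ amortized time~\cite{HLT01}. Storing it in a link-cut tree~\cite{ST83} allows binary search along its paths.
\end{itemize}

Write $\mathbf A\approx_\eta\mathbf M$ if $(1-\eta)\mathbf M\preceq\mathbf A\preceq(1+\eta)\mathbf M$. The \emph{leverage} of a weighted edge in a Laplacian $\mathbf M$ is its weight times the resistance between its ends in $\mathbf M$.

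\begin{fact}[Matrix Chernoff bound~\cite{Tro12}]\label{fact:mc}
Consider independent random weighted edges on at most $n$ vertices, whose union has expected Laplacian $\mathbf M$. If each always has leverage at most $\eta^2/(C\log m)$ in $\mathbf M$, where $\eta<1$, then with high probability their Laplacian is $\approx_\eta\mathbf M$.
\end{fact}

A graph has \emph{conductance at least $\alpha$} if every vertex set with at most half of the total degree is left by at least $\alpha$ times its total degree many edges. By ball growing, Cheeger's inequality and integration over level sets, respectively, such a graph has diameter $O(\alpha^{-1}\log m)$ and satisfies
\begin{equation}\label{eq:cond}
R(a,b)\le\frac{4}{\alpha^2\min\{d_a,d_b\}},\qquad
\min_{z\in\mathbb R}\sum_a d_a|y_a-z|\le\frac1\alpha\sum_{\{a,b\}\in E}|y_a-y_b|\quad\text{for all }y.
\end{equation}

\begin{fact}[Expander decomposition and pruning~\cite{SW19}]\label{fact:sw}
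In $\tO(m/\alpha)$ time one can, with high probability, partition the vertices into parts that induce graphs of conductance at least $\alpha$, with $O(\alpha m\log^3m)$ edges between parts. Under $k$ online edge deletions, one can split off singleton parts so that all parts keep conductance at least $\alpha/6$. This takes $\tO(k/\alpha^2)$ total time and puts $O(k/\alpha)$ further edges between parts.
\end{fact}

Here a part that loses more than an $\alpha/10$ fraction of its edges is split entirely into singletons. We end with two elementary probabilistic lemmas.

\begin{lemma}[Perturbing a Markov chain]\label{lem:pert}
Let a finite-state chain have continuous generator $Q_t$ and law $\mu_t$, for $0\le t\le t_0$.
\begin{enumerate}
\item[(i)] For any continuously differentiable family of distributions $\pi_t$,
\[
\|\mu_{t_0}-\pi_{t_0}\|_1\le\|\mu_0-\pi_0\|_1+\int_0^{t_0}\|\pi_tQ_t-\dot\pi_t\|_1\,dt .
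\]
\item[(ii)] Let a second chain have the same initial law, and let its rates out of each state $\xi$ differ from those of the first by $\epsilon_t(\xi)$ in total. The two trajectories can be coupled to agree except with probability $\int_0^{t_0}\E_{\mu_t}[\epsilon_t]\,dt$.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $\eta_t=\mu_t-\pi_t$ solves $\dot\eta=\eta Q+(\pi Q-\dot\pi)$, and stochastic matrices do not increase the $\ell_1$ norm. This gives (i). For (ii), let the chains take each jump together at the smaller of their two rates. They then separate at rate $\epsilon_t(\xi)$.
\end{proof}

\begin{lemma}[Concentration from observed squares]\label{lem:self}
Let $Z_i\in[-\frac12,\frac12]$ be independent. With probability at least $1-2e^{-\lambda}$, we have $|\sum_i(Z_i-\E Z_i)|\le\sum_iZ_i^2+\lambda$.
\end{lemma}
\begin{proof}
Since $e^{z-z^2}\le1+z$ for $z\ge-\frac12$, we have $\E e^{Z_i-Z_i^2}\le e^{\E Z_i}$. Multiply these bounds and apply Markov's inequality. Repeat with $-Z_i$.
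\end{proof}

\section{Fully Dynamic Spanning Trees on Expanders}

A \emph{$\gamma$-spectral expander} is a graph whose normalized Laplacian has second eigenvalue at least $\gamma$.

\begin{theorem}[Dynamic uniform spanning trees in expanders]\label{thm:exp}
A uniform spanning tree of a fully dynamic graph that is always a $\gamma$-spectral expander can be maintained in $O(\gamma^{-2}\log^3m)$ expected time per update. The data structure uses $\tO(m)$ preprocessing time and space.
\end{theorem}

We first describe a process that repairs the tree in any connected graph, given the electrical flow. We then drive it with short random walks.

\subsection{The Exchange Process}

Fix an update of the edge $e=\{u,v\}$. From now on, $G$ is the graph \emph{without} $e$, which is the old graph for an insertion and the new graph for a deletion. The symbols $\LL$, $\cT$ and $R(\cdot,\cdot)$ refer to $G$. Set
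\[
\chi=\one_u-\one_v,\qquad \phi=\LL^\dagger\chi,\qquad R=\phi_u-\phi_v=R(u,v)\le m.
\]
Let $\cF$ be the set of 2-forests of $G$ that separate $u$ from $v$. For $F\in\cF$, let $U_F$ be the component of $u$, and let $\partial F$ be the set of edges of $G$ leaving $U_F$. We identify $F$ with the tree $F+e$. The state space $\cT\cup\cF$ is then the set of spanning trees of $G+e$.

Time runs over $[0,t_0]$, where $t_0=C\ln m$. For an insertion put $\sigma=1$ and $w=\exp(t-t_0)$. For a deletion put $\sigma=-1$ and $w=\exp(-t)$. In both cases $\dot w=\sigma w$. By Fact~\ref{fact:kir},
\[
\pi_t(T)=\frac{\kappa}{|\cT|}\quad(T\in\cT),\qquad
\pi_t(F)=\frac{w\kappa}{|\cT|}\quad(F\in\cF),\qquad
\text{where }\kappa=\frac1{1+wR},
\]
is a probability distribution. At $w=1$ it is uniform on the spanning trees of $G+e$. At $w=m^{-C}$ it is at negligible distance from uniform on $\cT$. It therefore suffices to turn a sample of $\pi_0$ into a sample of $\pi_{t_0}$. In the negligible event that a deletion ends at a forest $F$, we add any edge of $\partial F$.

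\begin{definition}[Exchange process]\label{def:ex}
Let $g\in\mathbb R^V$, and let $q\ge0$ be a function on the oriented edges of $G$. Suppose both are continuous in $t$ and
\begin{equation}\label{eq:q}
q(a,b)-q(b,a)=\sigma(g_a-g_b).
\end{equation}
An \emph{exchange process with potential $g$} proposes each $(a,b)$ at rate $q(a,b)$. A proposal has an effect in two cases only.
\begin{itemize}
\item The state is a tree whose path from $u$ to $v$ crosses this edge from $a$ to $b$. Then the edge is removed with probability $w$.
\item The state is a forest $F$ with $a\notin U_F$ and $b\in U_F$. Then the edge is added.
\end{itemize}
\end{definition}

With the state stored in Euler-tour trees, a proposal takes $O(\log m)$ time. The next lemma measures how far the process is from following $\pi_t$.

\begin{lemma}[Surplus]\label{lem:surplus}
The generator $Q$ of an exchange process with potential $g$ satisfies $(\pi Q)(\xi)-\dot\pi(\xi)=\pi(\xi)\Gamma(\xi)$ at every state $\xi$. Here, with $z=g-\kappa\phi$, the \emph{surplus} $\Gamma$ is
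\[
\Gamma(T)=-\sigma w(z_u-z_v),\qquad \Gamma(F)=\sigma\,(\LL z)(U_F).
\]
In particular, the surplus of the potential $\kappa\phi$ is zero.
\end{lemma}
\begin{proof}
Let $T$ be obtained from $F$ by adding an edge $(a,b)$ with $a\in U_F$ and $b\notin U_F$. Since $\pi(F)=w\pi(T)$, the net flux from $T$ to $F$ is
\[
\pi(T)\,w\,q(a,b)-\pi(F)\,q(b,a)=\sigma\pi(F)(g_a-g_b).
\]
Summing over the $u$--$v$ path of $T$, and over $\partial F$, gives respectively
\[
(\pi Q)(T)=-\sigma w\,\pi(T)(g_u-g_v),\qquad (\pi Q)(F)=\sigma\pi(F)\,(\LL g)(U_F).
\]
Differentiating the definition of $\pi$ gives $\dot\pi(T)=-\sigma w\kappa R\,\pi(T)$ and $\dot\pi(F)=\sigma\kappa\,\pi(F)$. Subtract, using $\phi_u-\phi_v=R$ and $(\LL\phi)(U_F)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}

Let $G_w$ be $G$ together with $e$ at weight $w$, and let $\ell=\lceil C\gamma^{-1}\log m\rceil$. Algorithm~\ref{alg:exp} handles an update. It stores nothing besides the graph and the tree.

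\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Updating $e=\{u,v\}$ in an expander}\label{alg:exp}
\For{each ring $t\in[0,t_0]$ of a Poisson clock of rate $2\ell$, in order}{
 Pick $s\in\{u,v\}$ and $i\in\{1,\dots,\ell\}$ uniformly\;
 Run a lazy random walk of $i$ steps from $s$ in $G_{w(t)}$\;
 \If{its last step crosses an edge of $G$, from $a$ to $b$}{
  Propose $(a,b)$ if $(s,\sigma)\in\{(u,1),(v,-1)\}$, and propose $(b,a)$ otherwise\;
 }
}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $\mathbf A$ and $\DD$ be the adjacency and degree matrices of $G_w$, and let $\PP=\frac12(\mathbf I+\mathbf A\DD^{-1})$. For $\sigma=1$, the algorithm proposes $(a,b)$ at rate
\[
q(a,b)=\frac12\sum_{i=0}^{\ell-1}\Big((\DD^{-1}\PP^i\one_u)_a+(\DD^{-1}\PP^i\one_v)_b\Big).
\]
For $\sigma=-1$ the orientations are reversed. Hence \eqref{eq:q} holds with $g=\frac12\sum_{i<\ell}\DD^{-1}\PP^i\chi$. This is the rescaled difference of truncated hitting vectors used in~\cite{LS23,PSYZ26}.

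Adding $e$ does not decrease the Laplacian and at most doubles each degree. So $G_w$ has spectral gap at least $\gamma/2$, and
\[
\|\DD^{-1}\PP^i\chi\|_\infty\le\|\DD^{-1/2}\PP^i\chi\|_2\le\sqrt2\,(1-\gamma/4)^i.
\]
We may assume $\gamma\ge m^{-O(1)}$, since the graph is connected. The terms with $i\ge\ell$ therefore have a negligible sum.

Because $\mathbf I-\PP=\frac12(\LL+w\chi\chi^\top)\DD^{-1}$, the untruncated series solves $(\LL+w\chi\chi^\top)y=\chi$. So does $\kappa\phi$. Thus $g-\kappa\phi$ is a constant vector up to negligible error, and the surplus is negligible at every state. By Lemmas~\ref{lem:surplus} and~\ref{lem:pert}(i), each update adds a negligible amount to the distance from uniform. The total over $m^c$ updates is at most $m^{-c}$.

The clock rings $2\ell t_0$ times in expectation, and each ring costs $O(\ell+\log m)$ time. This gives the update time.
\end{proof}

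\section{Fully Dynamic Spanning Trees on General Graphs}

\begin{theorem}[Dynamic uniform spanning trees in general graphs]\label{thm:gen}
A uniform spanning tree of a fully dynamic connected graph can be maintained in $\tO(m^{33/34})$ expected amortized time per update. The expected preprocessing time and space are $\tO(m^{20/17})$.
\end{theorem}

Connectivity is not a real restriction. Join a new hub vertex to one vertex of each component. The hub edges are bridges, so the rest of the tree is a uniform maximal forest. We add a hub edge just before a component splits and remove one just after two components merge. The theorem then applies with $m+n$ in place of $m$.

Throughout this section we use the parameters
\[
\delta=\tfrac1{10}m^{-1/34},\qquad K=\lceil\delta^{-3}\rceil,\qquad \ell=\lceil CK^2\log m\rceil,\qquad \rho=\lceil C\ell\log m\rceil .
\]
Our target update time is $\tO(\delta m)$.

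\subsection{Correcting an Approximate Potential}

Suppose that $h\in\mathbb R^V$ satisfies
\begin{equation}\label{eq:h}
\|h-\phi\|_{\LL}\le2\delta\sqrt R.
\end{equation}
Put $\tR=h_u-h_v$ and $\tk=1/(1+w\tR)$. Cauchy--Schwarz gives $|\tR-R|\le2\delta R$, and hence $|\tk-\kappa|=w\kappa\tk|\tR-R|\le2\delta$. Define
\[
g^0=\tk h,\qquad g^1=\kappa\phi-\frac{1-\delta}{\delta}\,(g^0-\kappa\phi),
\]
and let $\Gamma^0$ and $\Gamma^1$ be their surpluses. The \emph{corrected process} has a state $\xi$ and a \emph{mode} $i\in\{0,1\}$. In mode $i$ it runs an exchange process with potential $g^i$, and it changes mode at rate $\Gamma^i(\xi)^+$.

\begin{lemma}[Exact correction]\label{lem:modes}
Let $(\theta_0,\theta_1)=(1-\delta,\delta)$. If the corrected process starts with law $\pi_0\otimes\theta$, then it has law $\pi_t\otimes\theta$ at every time $t$.
\end{lemma}
\begin{proof}
The surplus is linear in $g-\kappa\phi$, so $\theta_0\Gamma^0+\theta_1\Gamma^1=0$. By Lemma~\ref{lem:surplus}, the net flux into $(\xi,i)$ under $\pi_t\otimes\theta$ is
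\[
\theta_i\dot\pi(\xi)+\pi(\xi)\Big(\theta_i\Gamma^i(\xi)-\theta_i\Gamma^i(\xi)^++\theta_{1-i}\Gamma^{1-i}(\xi)^+\Big).
\]
The last term in the parentheses equals $\theta_i\Gamma^i(\xi)^-$, so the three terms cancel. Thus $\pi_t\otimes\theta$ solves the forward equation.
\end{proof}

Since $w\tk\tR=1-\tk$ and $w\kappa R=1-\kappa$, Lemma~\ref{lem:surplus} also gives
\begin{equation}\label{eq:gamma}
|\Gamma^0(T)|\le2\delta,\qquad |\Gamma^0(F)|\le2\delta+|(\LL h)(U_F)-1|.
\end{equation}

It remains to choose $h$ so that mode $0$ can be simulated without computing $h$. The running time analysis uses the following bounds.

\begin{lemma}[Moments of the cut]\label{lem:mom}
At every time $t$:
\begin{enumerate}
\item[(i)] the forests in $\cF$ that separate $a$ from $b$ have total probability at most $R(a,b)/R$;
\item[(ii)] $\sum_{F\in\cF}\pi_t(F)\,y(U_F)^2\le y^\top\LL^\dagger y/R$ for every $y$ with $y(V)=0$;
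\item[(iii)] $\sum_{F\in\cF}\pi_t(F)\,|\partial F|\le m/R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each forest has probability at most $1/(|\cT|R)$, so (i) follows from Fact~\ref{fact:kir}. For a 2-forest with a component $U$, we have $y(U)^2=-y(U)y(V\setminus U)$. By Fact~\ref{fact:kir}, the sum of this nonnegative quantity over all 2-forests is
\[
-|\cT|\sum_{a<b}y_ay_bR(a,b)=|\cT|\,y^\top\LL^\dagger y.
\]
This proves (ii). Finally, $\sum_F|\partial F|$ counts pairs of a tree and an edge on its $u$--$v$ path, so it is at most $m|\cT|$.
\end{proof}

\subsection{Dynamic Random Walks Between Terminals}\label{sec:walks}

We divide the updates into phases of $K^3$. At the start of a phase we apply Fact~\ref{fact:sw} with $\alpha=1/K$, and we prune as edges are deleted. An edge is \emph{inner} if it has been present since the phase began and its ends lie in the same part. All other edges are \emph{outer}. Let $d_a^\circ$ be the number of inner edges at $a$.

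We also keep a set $S$ of \emph{terminals}. At the start of the phase, take a closed walk that crosses every edge once in each direction, and cut it into blocks of $K$ steps, the last possibly shorter. Put into $S$ the first vertex of each block, all vertices of degree above $K$, and the ends of all outer edges. During the phase, add the ends of each updated edge before it changes, and the ends of each edge that becomes outer.

During a phase, $O(K^4)$ vertices join $S$, each with degree at most $K$. There are always $\tO(m/K)$ terminals and outer edges, and maintaining them takes $\tO(m/K)$ amortized time.

\begin{lemma}[Walk length]\label{lem:len}
A simple random walk from any vertex avoids $S$ for $i$ steps with probability at most $\sqrt{2m}\exp(-i/(2K^2))$.
\end{lemma}
\begin{proof}
Let $y$ vanish on $S$, and consider the graph at the start of the phase. If $a$ is the tail of a step in some block, Cauchy--Schwarz bounds $y_a^2$ by $K$ times the sum of the squared differences of $y$ along that block. Summing over all steps gives $\sum_ad_ay_a^2\le2K^2\|y\|_{\LL}^2$. Updates only change edges inside $S$, so they change neither side.

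The transition matrix killed at $S$ therefore has largest eigenvalue at most $1-1/(2K^2)$. It is nonnegative and self-adjoint for the degree-weighted inner product, so this eigenvalue is its norm. Apply its $i$th power to the all-ones vector, whose norm is at most $\sqrt{2m}$.
\end{proof}

Let $\tau(a)$ be the first terminal on a random walk from $a$, with $\tau(a)=a$ for $a\in S$. An \emph{excursion} along an edge out of a terminal crosses that edge and then walks randomly until it is at a terminal. It either consists of one outer edge or uses only inner edges of one part. So its ends are at distance, and hence at resistance, at most $B=O(K\log m)$.

Let $\mathcal G(a,a')$ be the expected number of visits to $a'$ by a walk from $a$ before it reaches $S$. This is zero if $a$ or $a'$ is a terminal. Reversibility gives $d_a\mathcal G(a,a')=d_{a'}\mathcal G(a',a)$. The next lemma plays the role of the congestion bound in~\cite{PSYZ26}.

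\begin{lemma}[Excursion congestion]\label{lem:cong}
Run one excursion along each edge out of $s\in S$. The expected number of crossings of an oriented edge $(a,b)$ is $\Pr[\tau(a)=s]$. Summed over all terminals, it is exactly $1$.
\end{lemma}
\begin{proof}
This is immediate for $a\in S$. Otherwise, summing over the edges $(s,a')$, the expectation is
\[
\sum_{(s,a')}\frac{\mathcal G(a',a)}{d_a}=\sum_{(s,a')}\frac{\mathcal G(a,a')}{d_{a'}}=\Pr[\tau(a)=s].\qedhere
\]
\end{proof}

In particular, the excursions along the inner edges out of $s$ have expected total length
\[
N_s=\sum_ad_a^\circ\Pr[\tau(a)=s].
\]

The \emph{harmonic extension} of $x\in\mathbb R^S$ is the vector $h$ with $h_a=\E x_{\tau(a)}$. Let $\SC$ be the Schur complement of $\LL$ onto $S$. We use its standard properties. The vector $\LL h$ equals $\SC x$ on $S$ and vanishes elsewhere, and $\|h\|_{\LL}=\|x\|_{\SC}$. Also, $y^\top\SC^\dagger y=y^\top\LL^\dagger y$ for every $y$ supported on $S$ with $y(S)=0$.

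We store $\rho$ independent excursions along each edge out of each terminal. Let $W$ be the multigraph on $S$ that joins the ends of each stored excursion by an edge of weight $1/(2\rho)$, with loops omitted. This graph is too large to read at each update, so we subsample it. Sampling by degrees inside expanders is the method of~\cite{ST04}.

\begin{lemma}[Sampled Schur complement]\label{lem:schur}
In $\tO(\delta m)$ expected amortized time per update, we can maintain the stored excursions and output numbers $\widetilde N_s$ and a graph $H$ with $\tO(\delta m)$ edges in expectation. The graph $H$ keeps each edge $f$ of $W$ independently with some probability $p_f$, at weight $1/(2\rho p_f)$. With high probability:
\begin{enumerate}
\item[(i)] $R(a,b)/(2\rho p_f)\le\delta^2$ for every edge $f=\{a,b\}$ of $W$;
\item[(ii)] $\LL_H\approx_\delta\SC$;
\item[(iii)] $N_s/2\le\widetilde N_s\le2N_s$ for every $s\in S$.
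\end{enumerate}
The expected space and initialization time are $\tO(mK^2)$.
\end{lemma}
\begin{proof}
\emph{Maintaining the walks.} At the start of a phase we generate all excursions and index them by the vertices they visit. By Lemma~\ref{lem:cong}, their expected total length is at most $2m\rho=\tO(mK^2)$. This amortizes to $\tO(m/K)$ per update.

When $a$ joins $S$, we cut each stored excursion at its first visit to $a$ and generate $\rho d_a$ new excursions from $a$. An update to an edge inside $S$ only adds or removes $2\rho$ one-step excursions. The set $S$ does not depend on the stored walks. So after every operation they are independent excursions of the current graph.

By Lemma~\ref{lem:cong}, adding $a$ cuts at most $\rho d_a$ excursions in expectation. A phase thus changes $O(K^4\cdot K\rho)=\tO(K^7)$ edges of $W$ in expectation. A new excursion has expected length at most $\ell$, and erasing a step is charged to its creation. The amortized cost is $\tO(K^6)$.

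\emph{Sampling.} At the start of a phase, apply Fact~\ref{fact:sw} to $W$ with $\alpha=1/(C\log^4m)$, and repeat on the edges between parts. This splits the edges into $O(\log m)$ layers, which we prune as edges of $W$ are deleted. Inserted edges, and edges that pruning puts between parts, get $p_f=1$. There are $\tO(K^7)\le\tO(\delta m)$ of these in expectation.

Every other edge gets $p_f=\min\{1,\beta/d\}$. Here $d$ is the smaller degree of its ends within its part, and $\beta=C^4\delta^{-2}\log^9m$. We sample each such edge from its end of smaller degree, breaking ties consistently and skipping through adjacency arrays by geometric jumps. The expected time is $\tO(\beta|S|)=\tO(m/(K\delta^2))=\tO(\delta m)$.

\emph{Accuracy.} We have $(\SC x)_s=\sum_{(s,a)}(x_s-\E x_{\tau(a)})$. So the weight of $\{s,s'\}$ in $\SC$ is $1/\rho$ times the expected number of stored excursions from $s$ to $s'$. By symmetry, $\E\LL_W=\SC$.

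Each edge of $W$ has leverage at most $B/(2\rho)=O(\delta^3/(C^2\log m))$, so Fact~\ref{fact:mc} gives $\LL_W\approx_{\delta/3}\SC$. By \eqref{eq:cond}, an edge with $p_f<1$ has leverage $O(\alpha^{-2}/\beta)=O(\delta^2/(C^2\log m))$ in $\LL_W$ after reweighting. This proves (i), and a second use of Fact~\ref{fact:mc} proves (ii).

Let $\rho\widetilde N_s$ be the total length of the stored excursions along inner edges out of $s$. If there are any, its mean is $\rho N_s\ge C\ell\log m$. By Lemma~\ref{lem:len}, truncating the lengths at $\ell$ has negligible effect. A Chernoff bound then gives (iii).
\end{proof}

\subsection{The Approximate Potential and Its Error}\label{sec:alarm}

We run two independent copies of Lemma~\ref{lem:schur} on the same terminals, obtaining $H_1$ and $H_2$. For an insertion, we take them after $u$ and $v$ join $S$ and before $e$ is inserted. For a deletion, we take them after $e$ is deleted and the parts are pruned. In both cases they describe $G$.

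Solve $\LL_{H_1}x=\chi$ to negligible error, and let $h$ be the exact harmonic extension of the computed $x$. We know $x$ and $\tR=x_u-x_v$, but we do not compute $h$.

\begin{lemma}[Approximate potential]\label{lem:pot}
With high probability, \eqref{eq:h} holds and $|x_a-x_b|\le2R(a,b)$ for all $a,b\in S$.
\end{lemma}
\begin{proof}
Since $u,v\in S$, the vector $\phi$ is the harmonic extension of its restriction $\phi_S$, and $\SC\phi_S=\chi$. By Lemma~\ref{lem:schur}(ii), an exact solution $x$ has
\[
\|h-\phi\|_{\LL}=\|x-\phi_S\|_{\SC}\le\frac{\delta}{1-\delta}\sqrt R.
\]
By symmetry of $\LL_{H_1}^\dagger$, the difference $x_a-x_b$ is the voltage between $u$ and $v$ when a unit current is sent from $a$ to $b$ in $H_1$. The maximum principle bounds its absolute value by $R_{H_1}(a,b)\le R(a,b)/(1-\delta)$. Resistances between distinct vertices are at least $1/m$, so the slack absorbs the solver's error.
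\end{proof}

The second copy bounds the surplus. Put $r=\LL_{H_2}x-\chi$ and $\lambda=C\ln m$. For an edge $f=\{a,b\}$ of $H_2$, let $j_f$ be its weight times $|x_a-x_b|$. Define the \emph{alarm rate} by $M(T)=2\delta$ for $T\in\cT$, and by
\[
M(F)=2\delta+|r(U_F)|+3\delta\lambda+\frac3\delta\sum_{f\in H_2:\ F\text{ separates the ends of }f}j_f^2 .
\]

\begin{lemma}[Alarm rate]\label{lem:alarm}
With high probability:
\begin{enumerate}
\item[(i)] $|\Gamma^0|\le M$ at all times, on all of $\cT$ and on all but a negligible fraction of $\cF$;
\item[(ii)] $\E_{\pi_t}M=O(\delta\log m)$ for all $t$;
\item[(iii)] $3j_f^2/\delta\le1$ for every edge $f$ of $H_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on an $x$ satisfying Lemma~\ref{lem:pot}. The second copy is independent of it. Lemma~\ref{lem:schur}(i) gives $j_f\le2\delta^2$, which proves (iii).

For (i), fix $F\in\cF$ and let $U=U_F$. For each stored excursion $f$ of the second copy, with ends $a$ and $b$, define
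\[
Z_f=\frac{(x_a-x_b)(\one_U(a)-\one_U(b))}{2\rho\delta}.
\]
These are independent and $|Z_f|\le B/(\rho\delta)\le\frac12$. Also $\delta\,\E\sum Z_f=(\SC x)(U\cap S)=(\LL h)(U)$. Except with probability $2\exp(-\lambda)$, Lemma~\ref{lem:self} gives
\[
\Big|\sum Z_f-(\LL h)(U)/\delta\Big|\le\sum Z_f^2+\lambda .
\]

Now condition on excursions and probabilities $p_f$ that satisfy Lemma~\ref{lem:schur}(i). Let $Z'_f=Z_f/p_f$ if $f$ is kept in $H_2$, and $Z'_f=0$ otherwise. Then $|Z'_f|\le2\delta$, $\E Z'_f=Z_f$, and $\delta\sum Z'_f=r(U)+1$. The variables $Y_f=Z_fZ'_f$ have mean $Z_f^2$ and satisfy $Y_f^2\le Y_f\le(Z'_f)^2$. Apply Lemma~\ref{lem:self} to both families. Except with probability $4\exp(-\lambda)$,
\[
\Big|\sum Z'_f-\sum Z_f\Big|\le\sum(Z'_f)^2+\lambda,\qquad \sum Z_f^2\le2\sum(Z'_f)^2+\lambda .
\]
The three inequalities together give
\[
|(\LL h)(U)-1|\le|r(U)|+3\delta\sum(Z'_f)^2+3\delta\lambda .
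\]
For $f\in H_2$, the value $|Z'_f|$ is $j_f/\delta$ if $F$ separates the ends of $f$, and $0$ otherwise. So \eqref{eq:gamma} yields $|\Gamma^0(F)|\le M(F)$ at all times. The expected fraction of forests for which this fails is negligible, and Markov's inequality proves (i).

For (ii), write $r=(\LL_{H_2}-\SC)x+\SC(x-\phi_S)$. Then
\[
\|r\|_{\SC^\dagger}\le\delta\|x\|_{\SC}+2\delta\sqrt R\le4\delta\sqrt R.
\]
By Lemma~\ref{lem:mom}(ii) and Cauchy--Schwarz, the term $|r(U_F)|$ contributes at most $4\delta$ to $\E_{\pi_t}M$. By Lemmas~\ref{lem:mom}(i) and~\ref{lem:schur}(i), the last term contributes at most
\[
\frac3\delta\sum_{f=\{a,b\}\in H_2}j_f^2\,\frac{R(a,b)}R\le\frac{3\delta\,\|x\|^2_{\LL_{H_2}}}{R}=O(\delta).\qedhere
\]
\end{proof}

\subsection{Proposals from Short Random Walks}

For each part, let $z$ be a median of $x$ over its terminals, weighted by the $\widetilde N_s$ of the first copy. For a singleton part $\{s\}$, take $z=x_s$. Put $y_s=\sigma(x_s-z)$ for each terminal $s$ of that part. Define
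\[
\bar q(a,b)=\begin{cases}\E\,y_{\tau(a)}^++\E\,y_{\tau(b)}^-&\text{on inner edges},\\ (\sigma(x_a-x_b))^+&\text{on outer edges}.\end{cases}
\]
Walks from the two ends of an inner edge stop in the same part. So $\bar q(a,b)-\bar q(b,a)=\sigma(h_a-h_b)$ on every edge, and we use $q=\tk\bar q$ in mode $0$.

\begin{lemma}[Generating proposals]\label{lem:prop}
Assume \eqref{eq:h} and the conclusions of Lemmas~\ref{lem:schur} and~\ref{lem:pot}. After $\tO(m/K)$ preparation time, the following hold.
\begin{enumerate}
\item[(i)] The total rate is $\sum_{(a,b)}\bar q(a,b)=\tO(K\sqrt{mR})$.
\item[(ii)] Proposals for all oriented edges can be generated at rates $\bar q$, up to negligible error, with $\tO(K^3\sqrt{mR})$ expected work per unit of time.
\item[(iii)] Proposals for one given oriented edge can be generated at rate $\bar q$ with $\tO(K^3)$ expected work per unit of time.
\end{enumerate}
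\end{lemma}
\begin{proof}
(i) By Cauchy--Schwarz, $\sum_{\{a,b\}\in E}|h_a-h_b|\le\sqrt m\,\|h\|_{\LL}=O(\sqrt{mR})$. This bounds the outer edges.

The inner edges contribute $\sum_sN_s|y_s|$. In each part, our $z$ minimizes $\sum_s\widetilde N_s|x_s-z|$, so it minimizes $\sum_sN_s|x_s-z|$ within a factor of $4$. For any $z'$, summing within the part,
\[
\sum_sN_s|x_s-z'|=\sum_ad_a^\circ\,\E|x_{\tau(a)}-z'|\le\sum_ad_a^\circ|h_a-z'|+\sum_ad_a^\circ\,\E|x_{\tau(a)}-h_a|.
\]
For the best $z'$, the first terms total $O(K\sqrt{mR})$ over all parts, by \eqref{eq:cond}. For the second terms, $h$ is a martingale along a walk stopped at $S$. Orthogonality of its increments, reversibility and Lemma~\ref{lem:len} give
\[
\sum_ad_a\,\E(x_{\tau(a)}-h_a)^2=\sum_{(a',b)}(h_{a'}-h_b)^2\sum_a\mathcal G(a',a)\le2\ell\,\|h\|_{\LL}^2 .
\]
By Cauchy--Schwarz, the second terms total $O(\sqrt{m\ell R})=\tO(K\sqrt{mR})$.

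(ii) The rates on outer edges are known explicitly. Give each terminal $s$ a clock of rate $\ell d_s^\circ|y_s|$. When it rings, run a fresh excursion along a uniform inner edge out of $s$, and pick $i\in\{1,\dots,\ell\}$ uniformly. If the excursion has an $i$th step, propose that step when $y_s>0$ and its reverse when $y_s<0$.

By Lemma~\ref{lem:cong}, this gives the rates $\bar q$, except for the steps after the $\ell$th. Their contribution is negligible by Lemma~\ref{lem:len}. A ring at $s$ costs $\tO(N_s/d_s^\circ)$ in expectation. The work per unit of time is thus $\tO(\ell\sum_sN_s|y_s|)=\tO(K^3\sqrt{mR})$.

(iii) Outer edges are again explicit. Each part has diameter at most $B$, so Lemma~\ref{lem:pot} gives $|y_s|\le2B$. For an inner edge, use a clock of rate $4B$. At each ring, run fresh walks from $a$ and $b$, and propose $(a,b)$ with probability $(y_{\tau(a)}^++y_{\tau(b)}^-)/(4B)$. The work per unit of time is $O(B\ell)=\tO(K^3)$.
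\end{proof}

The cost in (ii) is too high when $R$ is close to $m$. In that case, however, Lemma~\ref{lem:mom}(iii) says that the cut is usually small. We can then list it and use (iii).

\begin{lemma}[Listing a small cut]\label{lem:list}
Given the current state $F\in\cF$ and $\Lambda\ge1$, we can list $\partial F$, or report that $|\partial F|>\Lambda$, in $\tO(\Lambda)$ amortized time.
\end{lemma}
\begin{proof}
Keep an auxiliary spanning forest of $G$ using~\cite{HLT01}. While it connects $u$ to $v$, binary search along that path for an edge with exactly one end in $U_F$. Delete this edge from the auxiliary graph.

Only edges of $\partial F$ are deleted, and $F$ spans both sides of the cut. So $u$ and $v$ stay connected exactly until all of $\partial F$ has been found. Stop then, or once more than $\Lambda$ edges are found, and reinsert the deleted edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gen}}

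\begin{proof}[Proof of Theorem~\ref{thm:gen}]
The random choices of Sections~\ref{sec:walks} and~\ref{sec:alarm} never depend on the maintained tree. We condition on all of them, for the whole update sequence. With high probability, the conclusions of Lemmas~\ref{lem:schur}, \ref{lem:pot} and~\ref{lem:alarm} hold at every update, and we assume this for now. To handle an update, we draw a mode from $\theta$ and simulate the corrected process with fresh randomness, starting from the stored tree.

\paragraph{Exchanges in mode 0.}
Let $R_0=\sqrt m/K$ and $\Lambda=K\sqrt m$. At a state in $\cT$, we run the clocks of Lemma~\ref{lem:prop}(ii) slowed down by the factor $\min\{1,1/\tR\}$. This is at least $w\tk$, so discarding proposals with the right probability gives the removal rates $w\tk\bar q$.

On each arrival at a state $F\in\cF$, we apply Lemma~\ref{lem:list} if $\tR>R_0$. If it lists the cut, we use Lemma~\ref{lem:prop}(iii) on the cut edges, since no other proposal has an effect. In all other cases we use Lemma~\ref{lem:prop}(ii). Each proposal is retained with probability $\tk$. The two methods give the same transition rates, up to negligible error.

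\paragraph{Leaving mode 0.}
We run an alarm at rate $M(\xi)$. The value $r(U_F)$ is a sum of vertex weights in the Euler-tour trees. For the last term of $M$, each $f\in H_2$ has a clock of rate $3j_f^2/\delta\le1$, which sounds the alarm if the state separates the ends of $f$.

At an alarm, we compute $h$ and $\phi$ by two linear solves on $G$ and evaluate $\Gamma^0(\xi)$ and $M(\xi)$. We then change mode with probability $\min\{1,\Gamma^0(\xi)^+/M(\xi)\}$. This takes $\tO(m+|H_2|)$ time.

\paragraph{Mode 1.}
If the process starts in mode $1$, we also compute $h$ and $\phi$. We use $q(a,b)=(\sigma(g^1_a-g^1_b))^+$. For an edge $f=\{a,b\}$, let
\[
\beta_f=\delta^{-1}|(h-\phi)_a-(h-\phi)_b|+3|\phi_a-\phi_b|.
\]
We have $g^0-\kappa\phi=\tk(h-\phi)+(\tk-\kappa)\phi$. Hence, at all times, $g^1$ and $g^1-\kappa\phi$ each change by at most $\beta_f$ across $f$. In particular $q\le\beta_f$ on $f$, and $|\Gamma^1|\le\sum_f\beta_f$. By \eqref{eq:h}, $\sum_f\beta_f\le5\sqrt{mR}\le5m$.

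We store $\LL h$ as vertex weights, so that $\Gamma^1$ can be evaluated in $O(\log m)$ time. All events of mode $1$ are then obtained by thinning clocks of total rate $O(m)$.

\paragraph{Correctness.}
The simulated rates differ from those of the corrected process in three ways. The solves have negligible error. Lemma~\ref{lem:prop}(ii) has negligible error. Finally, the alarm may be too slow, by at most $m^{O(1)}$, on the forests excluded in Lemma~\ref{lem:alarm}(i). Those forests have negligible probability under every $\pi_t$.

By Lemmas~\ref{lem:modes} and~\ref{lem:pert}(ii), a simulation started from $\pi_0\otimes\theta$ follows the corrected process with high probability, and the latter ends with law $\pi_{t_0}\otimes\theta$. Each update therefore adds a negligible amount to the distance from uniform. This holds conditionally on the stored walks, so reusing them across updates causes no bias. The total error over $m^c$ updates is at most $m^{-c}$.

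\paragraph{Running time.}
From any state, the expected work of a simulation is bounded by a fixed polynomial in $m$. If our conditioning fails, we enforce such a bound by returning an arbitrary tree whenever $H_1$ is disconnected or a clock is too fast. So the negligible failure events contribute $o(1)$, and we may compute expectations under $\pi_t\otimes\theta$. Recall that $t_0=O(\log m)$.

Maintaining the walks, computing $x$ and $r$, and running the clocks on $H_2$ take $\tO(\delta m)$ time. By Lemma~\ref{lem:alarm}(ii), there are $\tO(\delta)$ alarms in expectation, which cost $\tO(\delta m)$. Mode $1$ has probability $\delta$ at every time, so it also costs $\tO(\delta m)$.

It remains to bound the exchanges in mode $0$. At states in $\cT$ they cost
\[
\tO\big(K^3\sqrt{mR}\,\min\{1,1/R\}\big)\le\tO(K^3\sqrt m).
\]
At states in $\cF$ with $\tR\le R_0$, they cost $\tO(K^3\sqrt{mR_0})=\tO(K^{5/2}m^{3/4})$.

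Now suppose $\tR>R_0$. By Lemma~\ref{lem:prop}(i) and $w\tk\le1/\tR$, there are $\tO(K\sqrt{m/R})$ arrivals in $\cF$ in expectation. This bound also covers the initial state and the returns from mode $1$. By Lemma~\ref{lem:mom}(iii), the state is a forest with $|\partial F|>\Lambda$ with probability at most $m/(R\Lambda)$. Listing, proposals on listed cuts, and proposals on large cuts therefore cost
\[
\tO\Big(\Lambda K\sqrt{m/R}+\Lambda K^3+\frac{m}{R\Lambda}\,K^3\sqrt{mR}\Big)
=\tO\Big(\frac{K^2m}{\sqrt R}+K^4\sqrt m\Big)
\le\tO\big(K^{5/2}m^{3/4}+K^4\sqrt m\big).
\]

Since $K=\Theta(m^{3/34})$, both $\delta m$ and $K^{5/2}m^{3/4}$ are $\Theta(m^{33/34})$, while $K^4\sqrt m=\Theta(m^{29/34})$. The preprocessing time and space are $\tO(mK^2)=\tO(m^{20/17})$, by Lemma~\ref{lem:schur}.
\end{proof}

\end{document}
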